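\documentclass[12pt,letterpaper]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[A priori bounds for mKdV systems]{\textit{A priori} bounds down to scaling for Hamiltonian systems of modified Korteweg--de Vries equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the systems $\partial_tu+A\partial_x^3u+\partial_x\nabla V(u)=0$ on $\R$, where $V$ is an arbitrary quartic form on $\R^d$ and $A$ is the identity, or any positive diagonal matrix outside an explicit null set. We prove \textit{a priori} bounds in $H^s(\R)$ for all $-\frac12<s<\frac12$, with a constant that grows more slowly than any power of the time. The exponent $-\frac12$ is the scaling exponent, and it is sharp for this class. Neither complete integrability nor a defocusing condition is assumed. As consequences we obtain global weak solutions for every $s>-\frac12$ and global well-posedness in $H^{1/4}$. The proof uses interaction Morawetz estimates with time-dependent frequency cutoffs. The cutoffs are built from an obstacle problem, which keeps them constant on the spectrum of any bound state that the solution may contain.
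\end{abstract}

\maketitle

\section{Introduction}

This paper concerns rough solutions to systems of modified Korteweg--de Vries (mKdV) equations on $\R$:
\begin{equation}\label{E:sys}
\partial_tu+A\partial_x^3u+\partial_x\nabla V(u)=0,\qquad u(0)=u_0 .
\end{equation}
Here $u(t,x)\in\R^d$, the potential $V$ is any real homogeneous polynomial of degree four, and $A=\operatorname{diag}(a_1,\dots,a_d)$ with $a_i>0$. We assume throughout that
\begin{equation}\label{E:NR}
\sum_{i=1}^d n_ia_i^{-1/2}\neq0\qquad\text{whenever $n_i\in\mathbb Z$ and $n_1+\dots+n_d$ is odd.}
\end{equation}
This holds when $A$ is the identity, and it holds for almost every $A$. The flow conserves the mass $\|u\|_{L^2}^2$ and the Hamiltonian
\[
\cH(u)=\int\tfrac12\,\partial_xu\cdot A\partial_xu-V(u)\,dx .
\]
It is invariant under $u\mapsto\lambda u(\lambda^3t,\lambda x)$, so the critical space is $\dot H^{-\frac12}$. The case $d=1$ is the focusing or defocusing mKdV equation. The class also contains the complex equation $\partial_tu+\partial_x^3u\pm\partial_x(|u|^2u)=0$ of plasma physics \cite{KSC}, which is not the integrable equation of Hirota, and the coupled system studied in \cite{CP}. For general $V$ no Lax pair is known.

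The contraction argument of Kenig-Ponce-Vega \cite{KPV1} applies to \eqref{E:sys} without change and gives local well-posedness in $H^s$ for $s\ge\frac14$. Together with the conservation laws, it shows that data in $H^\infty=\bigcap_sH^s$ have global solutions in $C(\R;H^\infty)$. We call these \emph{smooth} solutions. For scalar mKdV the solutions are global for all $s\geq\frac14$ \cite{CKSTT,Guo,Kish}, while uniform continuity of the flow is lost below $\frac14$ \cite{KPV2,CCT1}.

Christ-Holmer-Tataru \cite{CHT} showed that $H^s$ bounds for mKdV nevertheless persist for $s>-\frac18$. Their proof, like those in \cite{CCT2,KT1} for the cubic Schr\"odinger equation (NLS), does not use integrability. They expected the method to extend as far as $-\frac16$, and asked whether this number reflects the true behavior of solutions. For mKdV itself the question was settled by integrable methods. Koch-Tataru \cite{KT2} and Killip-Vi\c san-Zhang \cite{KVZ} constructed conserved quantities for every $s>-\frac12$, and Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved well-posedness in that range. These proofs depend on the Lax operator, and do not tell us what happens in its absence.

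Without integrability, the strongest results that we know concern equations of NLS type. Ifrim-Martinez-Tataru \cite{IMT}, building on \cite{IT1}, recently reached $s>-\frac12$ for small data under a \emph{defocusing} hypothesis. That hypothesis provides a global $L^6$ bound, which cannot hold when there are solitons. With no sign condition, Ifrim-Tataru \cite{IT2} control solutions of small mass $\eta$ for a time $\eta^{-4}$. In the scaling of \eqref{E:sys} this time corresponds exactly to $s=-\frac18$, as we explain below. Our main result is that the Hamiltonian structure alone gives the whole subcritical range, whatever the sign of the nonlinearity.

\begin{theorem}\label{T:main}
Assume \eqref{E:NR}. Let $-\frac12<s<\frac12$ and $\alpha>0$, and put $\delta=\min\{1,1+2s\}$. Then every smooth solution to \eqref{E:sys} satisfies
\begin{equation}\label{E:main}
\|u(t)\|_{H^s}\le C\,(1+|t|)^{\alpha}\,\bigl(1+\|u_0\|_{H^s}\bigr)^{\frac{2|s|}{\delta}+\alpha}\,\|u_0\|_{H^s},\qquad t\in\R,
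\end{equation}
where $C$ depends only on $A$, $V$, $s$ and $\alpha$.
\end{theorem}

For $s<0$, and apart from the loss $\alpha$, this is the bound known in the integrable case. In particular, nothing happens to these systems at $s=-\frac16$.

The lower endpoint cannot be improved, because \eqref{E:main} fails for focusing mKdV at every $s\le-\frac12$ (compare \cite[Appendix A]{HKV}). Indeed, take a mean zero solution that splits into a soliton and an antisoliton at distance $X(t)\to\infty$. The square of its $\dot H^{-1/2}$ norm grows like $\ln X(t)$, and rescaling rules out $s=-\frac12$. If $s<-\frac12$, rescale by $\lambda=X(t)$. The data then tend to zero in $H^s$, while the solution at time $\lambda^{-3}t$ approaches, up to translation, a difference of two Dirac masses.

The proof also gives a local smoothing bound, which allows us to pass to the limit in the nonlinearity.

\begin{corollary}\label{C:weak}
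Assume \eqref{E:NR}. For $-\frac12<s<\frac14$ and any $u_0\in H^s$ there is a global distributional solution $u\in L^3_{loc}(\R^2)$ to \eqref{E:sys} which is weakly continuous in time with values in $H^s$ and satisfies \eqref{E:main}. For $\frac14\le s<\frac12$ the system is globally well-posed in $H^s$.
\end{corollary}

For the system in \cite{CP}, global well-posedness was proved there for $s>\frac14$. Below $\frac14$ we make no claim of uniqueness or continuous dependence. Nor do we know whether the growth in time in \eqref{E:main}, or the condition \eqref{E:NR}, can be removed.

Behind Theorem \ref{T:main} is the fact that every system \eqref{E:sys} has infinitely many almost conserved quantities, on all polynomial time scales and with no localization of the data.

\begin{theorem}\label{T:freeze}
Assume \eqref{E:NR}. Let $\varphi\in C_c^\infty((0,\infty))$, $K\geq1$ and $\alpha>0$. If $u$ is a smooth solution with $\|u_0\|_{L^2}^2\le\eta\le1$, then
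\[
\Bigl|\sum_{i=1}^d\int\varphi(\sqrt{a_i}\,|\xi|)\bigl(|\hat u_i(t,\xi)|^2-|\hat u_i(0,\xi)|^2\bigr)\,d\xi\Bigr|\le C\eta^{2-\alpha}\qquad\text{for }|t|\le\eta^{-K},
\]
where $C$ depends only on $A$, $V$, $\varphi$, $K$ and $\alpha$.
\end{theorem}

The paper is organized as follows. In \S\ref{S:spaces} we introduce weighted spaces in which sharp frequency projections are harmless. In \S\ref{S:basic} we prove the multilinear estimates and describe the resonances. In \S\ref{S:normal} a Birkhoff normal form of high order removes the generation of harmonics, and we state the main estimate at unit frequency. The core of the argument is \S\ref{S:energy}, where we construct the moving cutoffs and prove a local energy bound for them. In \S\ref{S:bilinear} this is turned into a bilinear $L^2$ estimate. There we follow Ifrim-Tataru \cite{IT1} in combining frequency localized density-flux identities with interaction Morawetz functionals, whose one dimensional form goes back to Planchon-Vega \cite{PV}. The results stated above are proved in \S\ref{S:proof}.

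We end the introduction with a heuristic. After rescaling, the part of an $H^s$ solution at frequency $N$ becomes a wave of unit frequency and mass $\eta=N^{-1-2s}$, which has to be followed for a time $N^3$. Control for a time $\eta^{-4}$ therefore gives $s\ge-\frac18$, and the full range requires every power of $\eta^{-1}$. On these time scales the solution need not disperse. It may contain bound states, which occupy frequency intervals of length about $\eta$. Waves with different velocities cross once, so their interaction is integrable in time. The self-interaction of a bound state is not, and it contributes to the flux through any cutoff that varies on its spectrum.

We therefore cut only where the spectral density is small, and we let the cuts move. They cannot move far, because a narrow packet conserves both its mass and its action $\int|\hat u|^2|\xi|^{-1}d\xi$, and these two quantities fix its mean frequency. Weights that are flat on clusters are familiar from Graf's work on $N$-body scattering \cite{Graf}. Here the clusters are not known in advance, and we locate them by taking a convex envelope, that is, by solving a one dimensional obstacle problem. The resulting estimate for the flux does not close, since it involves the flux through slightly worse cuts. But that term comes with a positive power of $\eta$, so finitely many iterations beat any given power of the time.

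\section{Function spaces}
\label{S:spaces}

We fix $0<\delta\le1$, an integer $K>3/\delta$, and $0<\kappa\le\frac14$, and we set
\[
\sigma=\frac{\kappa}{8K+8},\qquad j_0=2K+6 .
\]
Unmarked norms and pairings are those of $L^2(\R)$.

A \emph{mode} is a pair $(\xi,i)$ consisting of a frequency and a component. We attach to it the number
\[
y=\sqrt{a_i}\,|\xi|,
\]
so that its group velocity is $-3y^2$. If $\chi$ is a function on $[0,\infty)$, then $\chi f$ is obtained by multiplying $\hat f_i(\xi)$ by $\chi(y)$. For an interval $I$ we write $f_I=1_If$, and $f_{\le N}=f_{[0,N]}$. We say that $f$ has \emph{spectrum} in $I$ if $f=f_I$. Bernstein's inequality reads $\|f_I\|_{L^\infty}^2\lesssim|I|\,\|f_I\|^2$. We fix a smooth function $\theta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\theta_N(y)=\theta(y/N)$. Dyadic intervals are those of the form $[n\ell,(n+1)\ell)$ with $n\ge0$ an integer and $\ell\in2^{\mathbb Z}$.

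Let $\mathcal M$ be the uncentered maximal operator, and let
\[
k(x)=\la x\ra^{\sigma-1}.
\]
Then $\mathcal Mk\le C_\sigma k$. We denote by $\cW$ the set of bounded continuous functions $W\ge0$ with $\mathcal MW\le C_\sigma W$. It contains the nonnegative constants. It is invariant under translations, dilations, and convolution with nonnegative integrable functions. We write
\[
f\prec g\qquad\text{if}\quad\|f\|_{L^2(W)}\lesssim\|g\|_{L^2(W)}\quad\text{uniformly for }W\in\cW .
\]

\begin{lemma}\label{L:weights}
The following hold with constants depending only on $\sigma$.
\begin{enumerate}
\item $\mathcal Mf\prec f$, and $m(D)f\prec\|m\|_{BV}f$, where $\|m\|_{BV}=\sup|m|+\Var m$.
\item If $|w'|\le W\in\cW$, then $|w(x)-w(x')|\lesssim|x-x'|\,W(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The nonzero elements of $\cW$ are $A_1$ weights with a fixed constant. Hence $\mathcal M$ and the Hilbert transform are bounded on $L^2(W)$, uniformly in $W$; see \cite[Chapter 7]{Duo}. By modulation the same holds for the Fourier projection on any half-line. A multiplier of bounded variation is a superposition of these. Part (2) follows from the definition of $\mathcal M$.
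\end{proof}

We will use part (1) without further mention. Note that if $f$ has spectrum in $I$, then only the $BV$ norm of the multiplier on $I$ matters. The interaction of two functions is measured by
\[
B(f,g)=\iint k(x-x')\,|f(x)|^2|g(x')|^2\,dx\,dx' .
\]
Since $k*|g|^2\in\cW$, we have $B(f',g')\lesssim B(f,g)$ whenever $f'\prec f$ and $g'\prec g$. Also $B(f,g)\le\|f\|^2\|g\|^2$.

\section{Basic estimates}
\label{S:basic}

\subsection{Multilinear forms}

A $j$-linear form with symbol $m$ is an expression
\[
\Lambda(g_1,\dots,g_j)=\sum_{i_1,\dots,i_j}\int_{\xi_1+\dots+\xi_j=0}m_{i_1\dots i_j}(\xi_1,\dots,\xi_j)\prod_{l=1}^j\hat g_{l,i_l}(\xi_l).
\]
We regard $m$ as a function on $j$-tuples of modes with $\sum\xi_l=0$, which we simply call \emph{tuples}. The same symbol defines a $(j-1)$-linear operator $T$, by $\Lambda=\la T(g_1,\dots,g_{j-1}),g_j\ra$. If the arguments have bounded spectrum, a smooth symbol can be truncated to one of compact support. We put $g^\sharp=\la x\ra^{-2}*|g|$. Then
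\[
g^\sharp\prec g,\qquad\|g^\sharp\|_{L^\infty}\lesssim\min\{\|g\|,\|g\|_{L^\infty}\}.
\]

\begin{lemma}[Multilinear estimates]\label{L:multi}
Let $j\ge4$ and $m\in C_c^\infty$. Then
\begin{gather}
|T(g_1,\dots,g_{j-1})|\lesssim\prod_{l<j}g_l^\sharp,\qquad|\Lambda(g_1,\dots,g_j)|\lesssim\int\prod_{l\le j}g_l^\sharp\,dx,\label{E:point}\\
|\Lambda(g_1,\dots,g_j)|\lesssim B(g_1,g_2)^{\frac12}B(g_3,g_4)^{\frac12}\prod_{l>4}\|g_l\|,\label{E:twopairs}
\end{gather}
with constants depending only on the support and the $C^{2j}$ norm of $m$. Moreover, if $w$ is a bounded $C^1$ function with $|w'|\le W\in\cW$, then
\begin{equation}\label{E:noether}
\Bigl|\sum_{l=1}^j\Lambda\bigl(g_1,\dots,\partial_x(wg_l),\dots,g_j\bigr)\Bigr|\lesssim\int W\prod_{l\le j}g_l^\sharp\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Extend $m$ to $C_c^\infty(\R^j)$. Suppressing the component indices, we have
\[
\Lambda=\iint\mathcal K(x_1,\dots,x_j)\,\Pi\,dx_1\cdots dx_j\,dx,\qquad\Pi=\prod_lg_l(x+x_l),
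\]
where $\mathcal K$ is a Schwartz function and $|\mathcal K|\lesssim\prod\la x_l\ra^{-2}$. The operator $T$ has a similar kernel in $j-1$ variables. This gives \eqref{E:point}. By Cauchy-Schwarz, $(g^\sharp)^2\lesssim\la x\ra^{-2}*|g|^2$. Hence $\int(f^\sharp g^\sharp)^2\,dx\lesssim B(f,g)$, and \eqref{E:twopairs} follows.

The sum in \eqref{E:noether} equals $-\iint\sum_l\partial_l\mathcal K\;w(x+x_l)\,\Pi$. Replacing $w(x+x_l)$ by $w(x)$ produces an acceptable error, by Lemma \ref{L:weights}(2). Since $\sum_l\partial_{x_l}\Pi=\partial_x\Pi$, what remains is $-\iint\mathcal K\,w'(x)\,\Pi$, which is also acceptable.
\end{proof}

\subsection{Resonances}

For a tuple, put $\Delta=\max y_l-\min y_l$. Given $\gamma>0$, we say that the tuple is \emph{split} if there are four distinct indices $l_1,\dots,l_4$ with
\[
|y_{l_1}-y_{l_2}|\ge\gamma\Delta,\qquad|y_{l_3}-y_{l_4}|\ge\gamma\Delta .
\]
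Split tuples are those for which \eqref{E:twopairs} is useful. The others turn out to be nonresonant. This is the only place where \eqref{E:NR} enters.

\begin{lemma}\label{L:res}
There is $0<\gamma<1$, depending only on $A$ and $j_0$, such that every tuple of even length $4\le j\le j_0^3$ with $\bar y=\max y_l>0$ has the following properties.
\begin{enumerate}
\item If $\Delta\le\gamma\bar y$, then $\sum_l\xi_l/y_l=0$.
\item If the tuple is not split, then $\min y_l\ge\gamma\bar y$ and $\bigl|\sum_la_{i_l}\xi_l^3\bigr|\ge\gamma\bar y^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the implicit constants are independent of $\gamma$. Write $\xi_l=s_ly_l$ with $s_l=\pm a_{i_l}^{-1/2}$. Sums of at most $j_0^3$ numbers $\pm a_i^{-1/2}$ form a finite set, so each of them is either zero or of size $\sim1$. In case (1) we have $\bar y\sum s_l=O(\Delta)$. Hence $\sum s_l=0$ if $\gamma$ is small.

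For (2), order the indices so that $y_1\le\dots\le y_j$. Either $y_{j-1}-y_1<\gamma\Delta$ or $y_j-y_2<\gamma\Delta$. Thus there are an index $e$ and a value $y_*$ among the $y_l$ such that
\[
|y_l-y_*|<\gamma\Delta\quad(l\ne e),\qquad|y_e-y_*|\ge(1-\gamma)\Delta .
\]
The number $r=\sum_{l\ne e}s_l$ is nonzero by \eqref{E:NR}, and $s_ey_e+ry_*=O(\gamma\Delta)$. For small $\gamma$ this gives $y_e\sim y_*\sim\bar y$, and the first claim follows. The same relation can be written as
\[
s_e(y_e-y_*)+(s_e+r)y_*=O(\gamma\Delta).
\]
It forces $s_e+r\ne0$, and then $\Delta\sim\bar y$. Finally,
\[
\sum_la_{i_l}\xi_l^3=\sum_l\xi_l(y_l^2-y_*^2)=\xi_e(y_e^2-y_*^2)+O(\gamma\bar y^3),
\]
which has size $\sim\bar y^3$.
\end{proof}

We fix this $\gamma$ from now on. We also fix $C_0=(2/\gamma)^{j_0}$, a dyadic number $\ell_0\le\gamma/(12C_0)$, and $c_0=\ell_0/(2C_0)$.

\section{Normal form}
\label{S:normal}

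For a functional $F$ we write $X_F=\partial_x\nabla F$. Then \eqref{E:sys} reads $\partial_tu=X_{\cH}(u)$. Let $\cH_2$ be the quadratic part of $\cH$.

\begin{lemma}[Normal form]\label{L:NF}
For every $M_*\ge2$ there are maps $\Phi,\Psi$ and a functional $Z=Z_4+Z_6+\dots+Z_{j_0}$ with the following properties.
\begin{enumerate}
\item $\Phi-\mathrm{id}$ and $\Psi-\mathrm{id}$ are sums of real multilinear operators of odd degrees between $3$ and $j_0-1$, with $C_c^\infty$ symbols. On the support of each symbol, the values of $y$ for the inputs and the output are at most $2M_*$, and are within a factor $C_0$ of one another.
\item $Z_j$ is given by a real symmetric $j$-linear form. Its symbol is smooth, and vanishes at every tuple which is not split and has $M_*^{-1}\le\bar y\le M_*$.
\item The expressions $\Psi(\Phi(v))-v$ and $d\Phi(v)X_{\cH}(v)-X_{\cH_2+Z}(\Phi(v))$ are finite sums of multilinear operators in $v$ of degree greater than $j_0$, with smooth symbols.
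\end{enumerate}
\end{lemma}

\begin{proof}
This is Birkhoff's procedure for the bracket $\{F,G\}=\la\nabla F,\partial_x\nabla G\ra$. Put $\Omega=\sum a_{i_l}\xi_l^3$. By Lemma \ref{L:res}(2), for each even $4\le j\le j_0$ there is a real, even, symmetric cutoff $\Theta_j\in C_c^\infty$ on $j$-tuples which equals $1$ on the tuples in (2), and is supported in
\[
\bigl\{\Omega\ne0,\ \ \min y_l\ge\tfrac12\gamma\bar y,\ \ \tfrac12M_*^{-1}\le\bar y\le2M_*\bigr\}.
\]
Taking the bracket with $\cH_2$ multiplies a symbol by $\pm i\Omega$.

Suppose that the degrees below $j$ have been treated, and let $m$ be the symmetric symbol of degree $j$ in the current Hamiltonian $F$. Let $G_j$ have the symbol $\pm\Theta_jm/(i\Omega)\in C_c^\infty$. The formal time one flow of $X_{G_j}$ preserves the bracket, and composition with it replaces $F$ by
\[
F+\{F,G_j\}+\tfrac12\{\{F,G_j\},G_j\}+\cdots .
\]
For the right choice of sign, this changes $m$ to $(1-\Theta_j)m$ and leaves the lower degrees untouched. All symbols remain smooth and all degrees remain even.

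After the step $j=j_0$ we have a formal canonical change of variables. Let $\Psi$ and $\Phi$ be the truncations, at degree $j_0-1$, of this map and of its inverse. Let $\cH_2+Z$ be the new Hamiltonian truncated at degree $j_0$. Then (2) holds. Before truncation, the two expressions in (3) vanish as formal series, which gives (3). Each term of $\Phi$ or $\Psi$ is a composition of fewer than $j_0$ of the operators $X_{G_j}$, which gives (1).
\end{proof}

The normal form acts on a bounded range of frequencies. The influence of much higher frequencies will be controlled by a downward induction, whose hypothesis we now describe. For $\eta>0$ and dyadic $N\ge1$, put
\[
\eta_N=\eta N^{-\delta}.
\]
A form of even degree $4\le j\le j_0^2$ is \emph{$N$-admissible} if its symbol is $N^{4-j}m(\xi/N)$, where $m$ is smooth, has $C^{2j_0^3}$ norm at most $1$, and is supported in $\{y_1\le c_0,\ \frac12\le\bar y\le2\}$. For a solution $u$ on $[0,T]$ we consider the following statement.

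\medskip
\noindent$(P_N)$\quad\emph{There is a function $e_N\geq0$ with $\|e_N\|_{L^1(0,T)}\le\eta_N^{2-\kappa}$ such that}
\[
|\Lambda(g,u(t),\dots,u(t))|\le e_N(t)
\]
\emph{whenever $\Lambda$ is $N$-admissible and $\|g\|_{L^2(W)}\le\|u_{\le c_0N}(t)\|_{L^2(W)}$ for all $W\in\cW$.}
\medskip

The main estimate of the paper is as follows.

\begin{proposition}\label{P:unit}
Let $\varphi\in C_c^\infty((0,\infty))$ be real. There is $\eta_0>0$ with the following property. Suppose that $\eta\le\eta_0$ and $T\le\eta^{-K}$, that $u$ is a smooth solution with
\begin{equation}\label{E:boot}
\|u_{\le N}(t)\|^2\le\eta_NN\qquad\text{for all dyadic $N\ge1$ and }0\le t\le T,
\end{equation}
and that $(P_N)$ holds for all $N\ge2$. Then $(P_1)$ holds, and for $0\le t\le T$ and $x_0\in\R$,
\begin{gather}
\|u_{\le1}(t)\|^2\le\|u_{\le2}(0)\|^2+C\eta^{2-2\kappa},\label{E:low}\\
|\la\varphi u(t),u(t)\ra-\la\varphi u(0),u(0)\ra|\le C\eta^{2-2\kappa},\label{E:phi}\\
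\int_0^T|u_{[1,2)}(t,x_0)|^2\,dt\le C\eta^{1-\kappa}.\label{E:smooth}
\end{gather}
\end{proposition}

The proof occupies the rest of this section and the next two, where the hypotheses of the proposition are in force. The constant $M_*$ will be chosen in \S\ref{S:bilinear}, and $\eta_0$ is chosen last. Implicit constants may depend on $M_*$ unless we say otherwise. They never depend on $\eta$, $T$ or $u$.

Fix a dyadic $N_*\ge8M_*/c_0$, and set
\[
v=\theta_{N_*}u,\qquad z=\Phi(v),\qquad r=v-\Psi(z).
\]
By \eqref{E:boot}, \eqref{E:point} and Lemma \ref{L:NF},
\begin{equation}\label{E:zsize}
\|z\|^2\lesssim\eta,\qquad\|z-v\|\lesssim\eta^{\frac32},\qquad\|r\|\lesssim\eta^{K+3}.
\end{equation}
By Lemma \ref{L:NF}(1) we also have, for $0\le a<b\le N_*$ and $W\in\cW$,
\begin{equation}\label{E:zloc}
z_{\le b}\prec u_{\le C_0b},\qquad\|u_{[a,b]}\|_{L^2(W)}\lesssim\|z_{[a/C_0,C_0b]}\|_{L^2(W)}+\|r\|_{L^2(W)} .
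\end{equation}
Put
\[
e(t)=\eta^{K+3}+\sum_{N\ge2}e_N(t),\qquad\text{so that}\quad\|e\|_{L^1(0,T)}\lesssim\eta^{2-\kappa}.
\]

\begin{lemma}[The equation for $z$]\label{L:eq}
Let $1\le M_1\le M_*$, let $M^\flat\ge4C_0^2M_1/c_0$ be dyadic, and put $Z^\flat(z)=Z(\theta_{M^\flat}z)$. If $g$ has spectrum in $[0,M_1]$ and $g\prec z_{\le M_1}(t)$, then
\begin{equation}\label{E:zeq}
\la\partial_tz,g\ra=-\la A\partial_x^3z,g\ra-dZ^\flat(z)[\partial_xg]+O(e(t)).
\end{equation}
\end{lemma}

\begin{proof}
The function $\tilde g=d\Phi(v)^*g$ has spectrum in $[0,2M_*]$, and $\tilde g\prec g\prec u_{\le C_0M_*}$. We have
\[
\la\partial_tz,g\ra=\la\partial_tv,\tilde g\ra=\la X_{\cH}(v),\tilde g\ra+\sum_{N>N_*}\bigl\la\nabla V(\theta_Nu)-\nabla V(\theta_{N/2}u),\partial_x\tilde g\bigr\ra .
\]
Insert the harmless factor $\theta_{c_0N/2}$ in front of $\partial_x\tilde g$. The $N$-th term then becomes a bounded multiple of an $N$-admissible form evaluated at $(\partial_x\tilde g,u,u,u)$. Here $\partial_x\tilde g\prec z_{\le M_1}\prec u_{\le c_0N}$. Indeed, by Lemma \ref{L:NF}(1), $z_{\le M_1}$ depends only on $u_{\le2M_*}$, and $c_0N\geq 2M_*$. So the sum is $O(e)$. By Lemma \ref{L:NF}(3), the first term equals $\la X_{\cH_2+Z}(z),g\ra+O(\eta^{K+3})$. This proves \eqref{E:zeq} with $Z$ in place of $Z^\flat$.

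In the difference $dZ(z)[\partial_xg]-dZ^\flat(z)[\partial_xg]$, at least one factor $z$ has $y\ge M^\flat$. Substitute $z=\Phi(\theta_{N_*}u)$. We obtain finitely many forms in $(\partial_xg,u,\dots,u)$ of even degree at most $j_0^2$, with $C_c^\infty$ symbols supported where $\bar y\ge M^\flat/C_0$. Decompose them dyadically in $\bar y$ as above. Only values $N\ge M^\flat/(2C_0)$ occur, and these satisfy $N\ge2$ and $c_0N/2\ge C_0M_1$. By \eqref{E:zloc} and $(P_N)$, the difference is $O(e)$.
\end{proof}

\section{Energy bound}
\label{S:energy}

Let $\mu=\mu_t$ be the spectral measure of $z(t)$, defined by $\mu(I)=\|z_I(t)\|^2$. Let $M$ be a large dyadic number. We denote by $\mathcal P_M$ the set of pairs $(I,J)$ of dyadic intervals of a common length $\ell>0$, with $I$ to the left of $J$, such that
\[
\ell\le\dist(I,J)\le M\ell,\qquad J\subset[0,M),\qquad J\not\subset[0,M^{-1}).
\]
Such a pair is \emph{$M$-light} at time $t$ if
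\[
\mu_t(H)\le M\eta^{\frac12}|H|\qquad\text{for every interval }H\supset I\cup J .
\]
Pairs with $\ell\gtrsim1$ are always light. Fix $x_0\in\R$. The quantity to be estimated is
\begin{equation}\label{E:q}
q_M(t)=\sum_{\substack{(I,J)\in\mathcal P_M\\ M\text{-light at time }t}}|I|\,B(z_I,z_J)+\eta\int k(x-x_0)\,|z_{[M^{-1},M]}|^2\,dx .
\end{equation}
The pairs of length $\ell$ contribute $O(\ell\eta^2)$. In particular,
\begin{equation}\label{E:trivial}
q_M(t)\lesssim\eta^2 .
\end{equation}
In this section we fix $M$, and we bound energy fluxes in terms of $q_{M'}$ for a larger constant $M'$.

\subsection{The obstacle problem}

Let $L$ be a large dyadic constant. It will be fixed in \S\ref{S:bilinear}, and depends only on $A$, $\sigma$ and $\gamma$. Let $h\sim\eta^{K+1}$ be dyadic, and put
\[
M_1=16LM^2,\qquad\cR=[M_1^{-1},M_1],\qquad\eps=16M_1^2\eta^{\frac12}.
\]
Let $M^\flat$ be the smallest value allowed in Lemma \ref{L:eq}. Let $\nu$ be the restriction of $y^{-1}d\mu$ to $[\frac12M_1^{-1},2M_1]$, and define
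\[
U(c)=\frac{\eps c^2}2-\int(c-y)_+\,d\nu(y),\qquad c\in\R .
\]
Thus $U''=\eps-\nu$. Let $\bar U$ be the largest convex function on $\R$ with $\bar U\le U$ on the grid $h\mathbb Z$. A \emph{contact point} is a grid point where $\bar U=U$. A \emph{gap} is an interval between consecutive contact points. The derivative
\[
p=\bar U'
\]
is nondecreasing, and it is constant on each gap. All these objects depend on $t$.

\begin{lemma}\label{L:obstacle}
The following hold at each time.
\begin{enumerate}
\item If $c\in\cR$ is a contact point and $\rho\ge h$, then $\mu([c-\rho,c+\rho])\le12M_1\eps\rho$.
\item $\Var(p;H)\le\eps(|H|+h)$ for every interval $H$.
\item A gap $S$ with $|S|>h$ satisfies $\eps|S|\lesssim\nu(S)$. In particular, the total length of such gaps is $O(\eta^{1/2})$.
\item Let $c,\rho\in h\mathbb Z$ with $\rho>0$. If $\nu(H)\le\frac1{16}\eps|H|$ for all intervals $H\supset(c-\rho,c+\rho)$, then $\bar U(c+\rho)+\bar U(c-\rho)-2\bar U(c)\ge\frac12\eps\rho^2$.
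\end{enumerate}
\end{lemma}

\begin{proof}
If $c$ is a contact point and $\rho\in h\mathbb N$, then
\[
0\le\bar U(c+\rho)+\bar U(c-\rho)-2\bar U(c)\le\eps\rho^2-\int(\rho-|y-c|)_+\,d\nu .
\]
Taking $\rho=h$, we see that each jump of $p$ is at most $\eps h$, which gives (2). It also follows that $\nu([c-\rho,c+\rho])\le6\eps\rho$ for all real $\rho\ge h$. This gives (1) for $\rho\le\frac12M_1^{-1}$. For larger $\rho$, (1) follows from \eqref{E:zsize}.

For (3), take a grid point in the closed middle third of $S$. There $U$ lies above its chord over $S$, so $\eps|S|^2\lesssim|S|\,\nu(S)$.

For (4), subtract from $U$ its tangent at $c$. Then $U(c)=0$, and
\[
U(x)\ge\tfrac12\eps(x-c)^2-\tfrac18\eps\bigl((x-c)^2+\rho^2\bigr).
\]
The right side is convex, so it is also a lower bound for $\bar U$. Hence $\bar U(c\pm\rho)\ge\frac14\eps\rho^2$, while $\bar U(c)\le0$.
\end{proof}

Put $L_0=10/\gamma$. By Lemma \ref{L:obstacle}(1), we can fix a dyadic $M'\ge4M^\flat$, \emph{depending on $M$ but not on $M_*$}, with the following property.
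\begin{equation}\label{E:Mprime}
\parbox{0.85\textwidth}{Two dyadic intervals of a common length $\ell\in[h,4M^\flat]$, at distance at least $\ell$ from each other and within distance $(4L_0+8M)\ell$ of the same contact point in $\cR$, form an $M'$-light pair in $\mathcal P_{M'}$.}
\end{equation}
We assume that $M_*\ge M'$, and we put
\[
E(t)=q_{M'}(t)+e(t).
\]

\subsection{Decomposition of the nonlinearity}

For each degree $j$, consider dyadic cubes $Q=I_1\times\dots\times I_j\subset[0,4M^\flat)^j$ in the variables $y_l$. Let $\ell_Q$ be the side of $Q$. Let $\Delta_Q$ be the length of the convex hull of $\bigcup I_l$, and let $H_Q$ be the closed $\ell_Q$-neighborhood of that hull. The maximal cubes with $\Delta_Q\ge L_0\ell_Q$ and $\ell_Q\ge h$ are called \emph{regular}. The rest of $[0,4M^\flat)^j$ is tiled by cubes of side $h$, which we call \emph{residual}. In both cases $\Delta_Q\le2L_0\ell_Q$. Consequently, the intervals $H_Q$ for cubes of a given side have bounded overlap.

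For any linear operator $\mathcal T$, we have
\begin{equation}\label{E:cubes}
dZ^\flat(z)[\partial_x\mathcal Tz]=\sum_j\sum_Q\sum_{l=1}^jZ_j^\flat\bigl(z_{I_1},\dots,\partial_x\mathcal Tz_{I_l},\dots,z_{I_j}\bigr),
\end{equation}
provided that $\mathcal T$ annihilates the modes with $y>M_1$. Suppose that $\mathcal T$ has $L^2$ operator norm $O(1)$. In the contribution of a residual cube, use \eqref{E:point} and apply Bernstein's inequality to two of the factors not containing $\mathcal T$. This shows that
\begin{equation}\label{E:residual}
\text{the residual cubes contribute}\quad O\Bigl(\sum_Qh\,\mu(H_Q)^2\Bigr)=O(h\eta^2)=O(E).
\end{equation}

A regular cube is \emph{active} if $H_Q$ contains a contact point in $\cR$. For such a cube we put
\[
b(Q)=\sum_{l,l':\ \dist(I_l,I_{l'})\ge\ell_Q}B(z_{I_l},z_{I_{l'}}).
\]

\begin{lemma}\label{L:cube}
We have $\sum_{Q\text{ active}}\ell_Q\,b(Q)\lesssim E$. Moreover, suppose that $Q$ is active, that $g_l\prec z_{I_l}$, and that $g_l$ has spectrum within distance $\ell_Q$ of $I_l$. Then
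\begin{equation}\label{E:cube}
|Z_j^\flat(g_1,\dots,g_j)|\lesssim b(Q).
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{E:Mprime}, since each pair arises from boundedly many cubes. For the second, we may assume that some tuple in the spectra of the $g_l$ has nonzero symbol. This tuple satisfies $\frac12M_1^{-1}\le\bar y\le2M^\flat$, so it is split, by Lemma \ref{L:NF}(2). It also satisfies $\gamma\Delta\ge\gamma(L_0-4)\ell_Q\ge6\ell_Q$. Hence there are four distinct indices with $\dist(I_{l_1},I_{l_2})\ge\ell_Q$ and $\dist(I_{l_3},I_{l_4})\ge\ell_Q$. Now apply \eqref{E:twopairs}.
\end{proof}

\subsection{Motion of the obstacle}

The next lemma is where the conservation of action is used.

\begin{lemma}\label{L:motion}
On each cell of the grid, $p$ is a Lipschitz function of $t$. For almost every $t$ there is a function $\beta\ge0$ on $\cR$, equal to a constant $\beta_S$ on each gap $S\subset\cR$, such that $\int_{\cR}\beta\,dy\lesssim E$ and
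\[
\bigl|\partial_t\bigl(p(y)-p(y')\bigr)\bigr|\lesssim\beta_S+\beta_{S'}\qquad\text{for $y\in S$, $y'\in S'$, and gaps $S,S'\subset\cR$.}
\]
\end{lemma}

\begin{proof}
On the cell $(c,c+h)$ we have
\[
p=\max_{c_1\le c}\ \min_{c_2\ge c+h}\ \frac{U(c_2)-U(c_1)}{c_2-c_1}.
\]
By Lemma \ref{L:obstacle}(3), we may restrict $c_1,c_2$ to the grid points within distance $1$ of $c$. Each quotient is $C^1$ in $t$, so $p$ is Lipschitz. Two Lipschitz functions have the same derivative almost everywhere on the set where they agree. Hence, for almost every $t$, we may compute $\partial_tp$ on a gap $S=(c_1,c_2)$ with its endpoints frozen. That is,
\[
\partial_tp=-\int r_S\,d(\partial_t\nu)\quad\text{on }S,\qquad r_S(y)=\frac{(c_2-y)_+-(c_1-y)_+}{c_2-c_1}.
\]

Let $\psi=r_S-r_{S'}$. It is supported in the convex hull of $S\cup S'$, and $\|\psi/y\|_{BV}\lesssim1$. We have to estimate $\la\partial_tz,(\psi/y)z\ra$. We apply \eqref{E:zeq}, in which the linear term vanishes, and then \eqref{E:cubes} and \eqref{E:residual}. It remains to consider the regular cubes for which some $I_l$ meets the support of $\psi$. On each of them the symbol of $Z_j^\flat$ is multiplied by
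\begin{equation}\label{E:symb}
i\sum_l\frac{\xi_l}{y_l}\,\psi(y_l).
\end{equation}
Note that the multiplier $\xi/y$ has bounded variation.

\medskip
\noindent\textit{Case 1.} $|H_Q|>\frac12\gamma M_1^{-1}$. Then $\ell_Q\gtrsim1$. Since gaps are short, $Q$ is active. By Lemma \ref{L:cube}, these cubes contribute $O(E)$.

\medskip
\noindent\textit{Case 2.} $|H_Q|\le\frac12\gamma M_1^{-1}$. By Lemma \ref{L:res}(1), we have both $\sum\xi_l=0$ and $\sum\xi_l/y_l=0$ on $Q$. So \eqref{E:symb} is unchanged when we subtract affine functions from $r_S$ and $r_{S'}$. If $H_Q$ contains no endpoint of $S$, this removes $r_S$ altogether. Otherwise $Q$ is active, and after subtracting a constant, $r_S$ has $BV$ norm $O(\min\{1,\ell_Q/|S|\})$ on $H_Q$. The same applies to $S'$.

\medskip
By \eqref{E:cube}, the desired bound therefore holds with
\[
\beta_S=E+\sum_{Q\text{ active},\ H_Q\cap\partial S\ne\emptyset}\min\{1,\ell_Q/|S|\}\,b(Q).
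\]
For a fixed $Q$, the sum of $\min\{|S|,\ell_Q\}$ over the gaps with an endpoint in $H_Q$ is $O(\ell_Q)$. Hence $\sum_S|S|\beta_S\lesssim E$, by Lemma \ref{L:cube}. We set $\beta=0$ on the rest of $\cR$.
\end{proof}

\subsection{Moving cutoffs}

Let $I$ be a dyadic interval of length $\ell\ge4h$, with left endpoint $y_I$. Let $I_-$ and $I_+$ be the adjacent intervals of length $\ell/2$, and put $\tilde I=I_-\cup I\cup I_+$. If $y_I=0$, we omit $I_-$. We say that $I$ is \emph{allowed} if $I_\pm\subset[2M_1^{-1},\frac12M_1]$. In that case, let $p_\pm$ be the average of $p$ over $I_\pm$, and define
\[
\chi_I(t,y)=\Gamma\Bigl(\frac{p(y)-p_-}{\eps\ell}\Bigr)\,\Gamma\Bigl(\frac{p_+-p(y)}{\eps\ell}\Bigr),\qquad\Gamma(x)=\min\{1,16x_+\}.
\]
If $y_I=0$, we omit the first factor. We write $z^I=\chi_Iz$. The cutoffs have the following properties.

\begin{enumerate}
\item[(C1)] $0\le\chi_I\le1$, and $\chi_I$ vanishes outside $\tilde I$. It jumps only at contact points in $\cR$, and $\Var(\chi_I;H)\lesssim\min\{1,|H|/\ell\}$ for $|H|\ge h$.
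\item[(C2)] If $\chi_I(t)\not\equiv0$, then $\tilde I$ contains a contact point in $\cR$. Consequently $\mu(H)\lesssim\eps|H|$ for all intervals $H\supset I$.
\item[(C3)] If $\nu(H)\le\frac1{16}\eps|H|$ for every interval $H$ that contains $I_-$ or $I_+$, then $\chi_I=1$ on $I$. This is always so if $\ell\gtrsim1$.
\end{enumerate}

Indeed, (C1) follows from the monotonicity of $p$ and Lemma \ref{L:obstacle}(2). For (C2), a nonzero cutoff requires $p_+>p_-$, unless $y_I=0$. If $y_I=0$, then $\ell\gtrsim1$, and $I_+$ contains a contact point because gaps are short. For (C3), let $c$ be the center of $I_-$ and $\rho=\ell/4$. For $y\in I$, Lemma \ref{L:obstacle}(4) gives
\[
p(y)-p_-\ge\frac{\bar U(c+\rho)-\bar U(c)}\rho-\frac{\bar U(c+\rho)-\bar U(c-\rho)}{2\rho}\ge\frac{\eps\ell}{16}.
\]
The other factor is treated in the same way. When $y_I=0$, (C3) shows that $\chi_I=1$ near the origin, so there are no jumps outside $\cR$.

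Put $C_A=3\max_ia_i^{-1/2}$. We can now state the local form of the energy bound.

\begin{proposition}[Local energy bound]\label{P:local}
There are constants $C_1$ and $C_2$, depending only on $A$, $\sigma$ and $\gamma$, such that for almost every $t$ the following holds. There are numbers $D_I\ge0$, indexed by the allowed intervals, with
\begin{equation}\label{E:Dsum}
\sum_{|I|=\ell}D_I\lesssim E\qquad\text{for each }\ell .
\end{equation}
Let $I$ be allowed, $\ell=|I|$, and let $I^*$ be the $C_2\ell$-neighborhood of $I$. Let $w$ be a real function with $\hat w$ supported in $\{|\xi|\le C_A\ell\}$, such that
\[
\|w\|_{L^\infty}+\|w'\|_{L^1}\le\omega,\qquad|w'|\le W\in\cW .
\]
Then
\begin{equation}\label{E:local}
\begin{aligned}
\Bigl|\int w\,\partial_t|z^I|^2\,dx+3y_I^2\int w'|z^I|^2\,dx\Bigr|\le{}&C_1\ell(y_I+\ell)\,\|z^I\|_{L^2(W)}^2\\
&+C|\ln\eta|\Bigl(\eta^{\frac12}\ell\,\|z_{I^*}\|_{L^2(W)}^2+\frac{\omega D_I}\ell\Bigr).
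\end{aligned}
\end{equation}
The left side vanishes if $\chi_I(t)\equiv0$.
\end{proposition}

\begin{proof}
We take
\[
D_I=\ell E+\int_{\tilde I\cap\cR}\beta\,dy+\sum_{Q\text{ active},\ H_Q\cap\tilde I\ne\emptyset}\min\{\ell,\ell_Q\}\,b(Q).
\]
Each $H_Q$ meets $O(1+\ell_Q/\ell)$ of the intervals $\tilde I$. So \eqref{E:Dsum} follows from Lemmas \ref{L:cube} and \ref{L:motion}.

We may assume that $\omega=1$ and that $\chi=\chi_I\not\equiv0$. By \eqref{E:zeq} with $g=\chi(w\chi z)$,
\[
\int w\,\partial_t|z^I|^2\,dx=-2\la A\partial_x^3z^I,wz^I\ra+2\la(\partial_t\chi)z,wz^I\ra-2\,dZ^\flat(z)[\partial_x\chi(w\chi z)]+O(E).
\]
We consider the three terms in turn.

\medskip
\noindent\textit{Step 1. The linear term.} For $f=z^I$ we have
\[
-2f\cdot A\partial_x^3f=\partial_x\bigl(3f\cdot y^2f+\tfrac12\partial_x^2(f\cdot Af)\bigr),
\]
where $y^2=-A\partial_x^2$. So the term equals $-3\int w'f\cdot y^2f-\frac12\int w'''f\cdot Af$. Now $(y^2-y_I^2)f\prec\ell(y_I+\ell)f$, and $|w'''|\lesssim\ell^2\mathcal MW\lesssim\ell^2W$. The constants here depend only on $A$ and $\sigma$. This accounts for the term with $C_1$.

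\medskip
\noindent\textit{Step 2. The motion of the cutoff.} For almost every $t$, the function $\partial_t\chi$ is equal to a constant $\dot\chi_S$ on each gap $S$. It vanishes unless $0<\chi<1$ on $S$, and then $S\subset\tilde I\cap\cR$. By Lemma \ref{L:motion},
\[
|\dot\chi_S|\lesssim\frac1{\eps\ell}\Bigl(\beta_S+\frac1\ell\int_{\tilde I\cap\cR}\beta\,dy\Bigr),\qquad\text{and hence}\qquad\sum_S\eps|S|\,|\dot\chi_S|\lesssim\frac{D_I}\ell .
\]
It therefore suffices to prove that $|\la z_S,wz^I\ra|\lesssim|\ln\eta|\,\eps|S|$.

The endpoints of $S$ are contact points, so Lemma \ref{L:obstacle}(1) applies. The part of $z^I$ within distance $|S|$ of $S$ contributes $O(\eps|S|)$, by Cauchy-Schwarz. For the part at distance $\rho\in[2^n|S|,2^{n+1}|S|)$ we use $|\hat w(\xi)|\lesssim|\xi|^{-1}$. The Fourier transforms of $z_S$ and of this part have $L^1$ norms $O(\eps^{1/2}|S|)$ and $O(\eps^{1/2}\rho)$. So this part also contributes $O(\eps|S|)$. There are $O(|\ln\eta|)$ values of $n$.

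\medskip
\noindent\textit{Step 3. The nonlinear term.} We use \eqref{E:cubes} and \eqref{E:residual} with $\mathcal T=\chi w\chi$. It remains to consider the regular cubes for which some $I_l$ meets $\tilde I$. Put $C_3=C_A\max_i\sqrt{a_i}\ge3$.

If $\ell_Q\ge C_3\ell$, then $H_Q\supset\tilde I$, so $Q$ is active by (C2). Multiplication by $w$ moves the spectrum by at most $\ell_Q$. By \eqref{E:cube}, the cube contributes $O(b(Q))$. The sum over these cubes is $O(D_I/\ell)$.

Suppose now that $\ell_Q<C_3\ell$. Then $H_Q\subset I^*$, provided that $C_2=(2L_0+2)C_3+1$. Write $w=w_1+w_2$, where $w_1$ is a mollification of $w$ on the scale $\ell_Q^{-1}$ with $\hat w_1$ supported in $\{|\xi|\max_i\sqrt{a_i}\le\ell_Q\}$. By Lemma \ref{L:weights},
\[
\|w_1\|_{L^\infty}\lesssim1,\qquad|w_1'|\lesssim W,\qquad|w_2|\lesssim\ell_Q^{-1}W .
\]
Let $\chi_Q$ be a value of $\chi$ on $H_Q$. We split
\[
\mathcal T=\chi w_2\chi+\chi_Q^2w_1+(\chi w_1\chi-\chi_Q^2w_1).
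\]

The first part contributes terms $-\la w_2\chi z_{I_l},\chi\partial_xG\ra$, where $G$ is a multilinear expression in the other $j-1\ge3$ factors. By \eqref{E:point}, and Bernstein's inequality for two of these factors, $G\prec\ell_Q\,\mu(H_Q)\,z_{I^*}$. So these terms are
\begin{equation}\label{E:flux}
O\bigl(\mu(H_Q)\,\|z_{I^*}\|_{L^2(W)}^2\bigr).
\end{equation}
For the second part we sum over $l$ and use \eqref{E:noether}. Applying Bernstein's inequality to two factors, we again obtain \eqref{E:flux}. For cubes of a given side, (C2) gives $\sum_Q\mu(H_Q)\lesssim\mu(I^*)\lesssim\eta^{1/2}\ell$. There are $O(|\ln\eta|)$ possible sides, so the sum of \eqref{E:flux} over $Q$ is acceptable.

The third part is $(\chi-\chi_Q)w_1\chi+\chi_Qw_1(\chi-\chi_Q)$. The functions $z_{I_l}$ and $w_1\chi z_{I_l}$ have spectrum in $H_Q$. So this part contributes nothing unless $\chi$ jumps in $H_Q$, in which case $Q$ is active. By (C1) and \eqref{E:cube}, it then contributes $O(\ell_Q\ell^{-1}b(Q))$. The sum over $Q$ is $O(D_I/\ell)$.
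\end{proof}

\section{Bilinear estimate}
\label{S:bilinear}

We now fix a dyadic number $L\ge\max\{4C_1,8C_2\}$.

\begin{proposition}[Bilinear estimate]\label{P:bilinear}
If $M_*\ge M'$ and $\eta$ is small enough, then
\begin{equation}\label{E:iterate}
\int_0^Tq_M\,dt\le\eta^{2-\frac\kappa2}+\eta^{\frac14}\int_0^Tq_{M'}\,dt .
\end{equation}
\end{proposition}

\begin{proof}
Let $\vartheta\ge0$ be an even Schwartz function with integral $1$, whose Fourier transform is supported in $\{|\xi|\max_i\sqrt{a_i}\le M_1^{-1}\}$. Put $\tilde k=\vartheta*k$. Then $\tilde k\in\cW$ and $\tilde k\sim k$. Let $\tilde B$ be defined like $B$, with $\tilde k$ in place of $k$. Let $\zeta$ be the odd function with
\[
\zeta'=\vartheta*\bigl(k\,1_{\{|x|\le\eta^{-2K-2}\}}\bigr).
\]
By the choice of $\sigma$,
\begin{equation}\label{E:zeta}
0\le\zeta'\le\tilde k\le\zeta'+\eta^{K+1},\qquad\|\zeta\|_{L^\infty}+\|\zeta'\|_{L^1}\lesssim\eta^{-\frac\kappa4}.
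\end{equation}

\medskip
\noindent\textit{Step 1. The sum over pairs.} The pairs of length less than $4Lh$ contribute $O(\eta^{K+3})$ to $q_M$. Let $(I,J)\in\mathcal P_M$ have length $\ell\ge4Lh$. We do not assume that it is light. Cut $I$ and $J$ into dyadic intervals $I'$ and $J'$ of length $\ell'=\ell/L$.

These intervals are allowed, because either $\ell\ge(4M^2)^{-1}$ or $y_I\ge(2M)^{-1}$. Suppose that $(I,J)$ is $M$-light at time $t$, and let $H$ contain one of $I'_\pm$, $J'_\pm$. The convex hull of $H\cup I\cup J$ has length at most $8LM|H|$, so
\[
\nu(H)\le2M_1\cdot8LM^2\eta^{\frac12}|H|=\tfrac1{16}\eps|H| .
\]
By (C3), $\chi_{I'}=1$ on $I'$ and $\chi_{J'}=1$ on $J'$. Hence, at such times,
\begin{equation}\label{E:cover}
B(z_I,z_J)\lesssim\sum_{I',J'}\tilde B(z^{I'},z^{J'}).
\end{equation}

For fixed $I'$ and $J'$ we use the interaction Morawetz functional
\[
\mathcal I(t)=\iint\zeta(x-x')\,|z^{I'}(x)|^2\,|z^{J'}(x')|^2\,dx\,dx' .
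\]
It is Lipschitz in $t$, and its derivative vanishes unless both cutoffs are nonzero. To compute the derivative we apply Proposition \ref{P:local} twice. For $I'$ we take
\[
w=\zeta*|z^{J'}|^2,\qquad W=\tilde k*|z^{J'}|^2 .
\]
For $J'$ we take $w=-\zeta*|z^{I'}|^2$ and $W=\tilde k*|z^{I'}|^2$.

Let us check the hypotheses. The Fourier transform of $|z^{J'}|^2$ has a part in $\{|\xi|\le C_A\ell'\}$, coming from frequencies of opposite signs. The rest comes from frequencies of equal signs, and is removed by $\vartheta$. The same is true of $|z^{I'}|^2$, except that if $y_{I'}=0$ the whole Fourier transform lies in $\{|\xi|\le C_A\ell'\}$. By (C2) and \eqref{E:zeta}, we may take $\omega\lesssim\eta^{\frac12-\frac\kappa4}\ell'$ in both cases.

The main terms in \eqref{E:local} add up to
\[
3(y_{J'}^2-y_{I'}^2)\iint\zeta'(x-x')\,|z^{I'}(x)|^2|z^{J'}(x')|^2\ge3\ell y_{J'}\bigl(\tilde B(z^{I'},z^{J'})-\eta^{K+1}\mu(\tilde I')\mu(\tilde J')\bigr).
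\]
The two terms containing $C_1$ add up to at most $4C_1\ell'y_{J'}\tilde B(z^{I'},z^{J'})$. They can be absorbed, since $L\ge4C_1$. As $y_{J'}\sim1$, we obtain
\begin{equation}\label{E:mor}
\begin{aligned}
\ell\int_0^T\tilde B(z^{I'},z^{J'})\,dt\lesssim{}&|\mathcal I(0)|+|\mathcal I(T)|+\ell\eta^{K+1}\int_0^T\mu(\tilde I')\mu(\tilde J')\,dt\\
&+|\ln\eta|\int_0^T\Bigl(\eta^{\frac12}\ell\,F+\eta^{\frac12-\frac\kappa4}(D_{I'}+D_{J'})\Bigr)dt .
\end{aligned}
\end{equation}
Here $F=B(z_{I'^*},z_{J'^*})$ when both cutoffs are nonzero, and $F=0$ otherwise.

Since $L\ge8C_2$, the intervals $I'^*$ and $J'^*$ lie within distance $\ell/8$ of $I$ and $J$. Cover them by dyadic intervals of length $\ell/4$. When $F\ne0$, (C2) and \eqref{E:Mprime} show that the resulting pairs are $M'$-light. Thus the sum of $\ell F$ over all $(I,J)$, $I'$ and $J'$ is $O(q_{M'})$.

For each length $\ell$, the sum of the terms $D_{I'}+D_{J'}$ is $O(E)$, by \eqref{E:Dsum}. For each $\ell$ and $t$, the sum of the terms $|\mathcal I(t)|$ is $O(\eta^{2-\frac\kappa4})$. There are $O(|\ln\eta|)$ lengths. By \eqref{E:cover} and \eqref{E:mor}, the time integral of the sum in \eqref{E:q} is therefore
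\begin{equation}\label{E:total}
O\Bigl(\eta^{-\frac\kappa4}|\ln\eta|^2\Bigl(\eta^2+\eta^{\frac12}\int_0^TE\,dt\Bigr)\Bigr).
\end{equation}

\medskip
\noindent\textit{Step 2. The local smoothing term.} Cut $[M^{-1},M)$ into dyadic intervals $I'$ of length $(LM)^{-1}$. They are allowed, and $\chi_{I'}=1$ on $I'$ at all times. Apply Proposition \ref{P:local} with $w=\zeta(\cdot-x_0)$ and $W=\tilde k(\cdot-x_0)$, and integrate in time. As before, the term containing $C_1$ is absorbed by the main term. Since $I'^*\subset[M'^{-1},M']$, we get
\[
\int_0^T\!\!\int k(x-x_0)|z^{I'}|^2\,dx\,dt\lesssim\eta^{1-\frac\kappa4}+|\ln\eta|\int_0^T\bigl(\eta^{-\frac12}q_{M'}+\eta^{-\frac\kappa4}E\bigr)\,dt .
\]
After multiplication by $\eta$, this is also bounded by \eqref{E:total}.

\medskip
Finally, $\int_0^TE\,dt\lesssim\int_0^Tq_{M'}\,dt+\eta^{2-\kappa}$ and $\kappa\le\frac14$. So \eqref{E:total} implies \eqref{E:iterate} for small $\eta$.
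\end{proof}

\begin{proof}[Proof of Proposition \ref{P:unit}]
Choose a dyadic $M\ge8C_0/\ell_0$ such that $\varphi$ is supported in $[M^{-1},M]$. Apply the map $M\mapsto M'$ a total of $4K+1$ times, and let $M_*$ be the result. This is legitimate because that map does not depend on $M_*$. Now iterate \eqref{E:iterate}. At the last step use \eqref{E:trivial}, which bounds the integral by $C\eta^{2-K}$. We obtain
\begin{equation}\label{E:qbound}
\int_0^T(q_M+q_{M'})\,dt\lesssim\eta^{2-\frac\kappa2},\qquad\int_0^TE\,dt\lesssim\eta^{2-\kappa}.
\end{equation}
From now on, the objects of \S\ref{S:energy} are those associated with this $M$.

\medskip
\noindent\textit{Proof of $(P_1)$.} Let $\Lambda$ be $1$-admissible and let $g$ be as in $(P_1)$. We may assume that $g$ has spectrum in $[0,c_0]$. By \eqref{E:zloc}, its $L^2(W)$ norms are controlled by those of $z_{[0,\ell_0)}$ and $r$.

In $\Lambda(g,u,\dots,u)$ we may replace $u$ by $v=\Psi(z)+r$. Up to an error $O(\eta^{K+3})$, this gives forms in $(g,z,\dots,z)$ of even degree at most $j_0^3$. Their symbols are bounded in $C^{2j_0^3}$, and are supported where
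\[
y_1\le c_0,\qquad(2C_0)^{-1}\le\bar y\le2C_0 .
\]
By Lemma \ref{L:res}(2), every such tuple is split. Moreover $\gamma\Delta\ge3\ell_0$. Cut each factor $z$ into pieces with spectrum in dyadic intervals of length $\ell_0$, and apply \eqref{E:twopairs}. The pairs that occur belong to $\mathcal P_M$ and are light. Hence
\[
|\Lambda(g,u,\dots,u)|\le C\bigl(q_M(t)+\eta^{K+3}\bigr).
\]
By \eqref{E:qbound}, the right side has integral at most $\eta^{2-\kappa}$ when $\eta$ is small.

\medskip
\noindent\textit{Proof of \eqref{E:low}.} Apply Proposition \ref{P:local} with $I=[0,1)$, $w=1$ and $W=0$. It gives $|\partial_t\|z^I\|^2|\lesssim|\ln\eta|\,E$. Since $1_{[0,1)}\le\chi_I\le1_{[0,2]}$, the claim follows from \eqref{E:qbound} and \eqref{E:zsize}.

\medskip
\noindent\textit{Proof of \eqref{E:phi}.} Put $\psi(y)=y\varphi(y)$. Since $U''=\eps-\nu$,
\[
\la\varphi z,z\ra=\int\psi\,d\nu=\eps\int\psi\,dy+\int\psi'p\,dy-\int\psi''(U-\bar U)\,dy .
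\]
By Lemma \ref{L:obstacle}(1), we have $|U-\bar U|\lesssim\eps|S|^2$ on each gap $S\subset\cR$. By Lemma \ref{L:obstacle}(3), the last integral is therefore $O(\eps\eta^{3/2}+\eps h^2)=O(\eta^2)$. Since $\int\psi'\,dy=0$, Lemma \ref{L:motion} gives $|\partial_t\int\psi'p\,dy|\lesssim E$. Now use \eqref{E:qbound} and \eqref{E:zsize}.

\medskip
\noindent\textit{Proof of \eqref{E:smooth}.} The function $f=u_{[1,2)}$ has bounded spectrum, so $|f(x_0)|^2\lesssim\int k(x-x_0)|f|^2\,dx$. By \eqref{E:zloc}, this is $O(\eta^{-1}q_M+\eta^{K+3})$. We conclude by \eqref{E:qbound}.
\end{proof}

\section{Proof of Theorem \ref{T:main}}
\label{S:proof}

By the symmetry $(t,x)\mapsto(-t,-x)$, it suffices to consider positive times. We begin with a result for small data at all frequencies.

\begin{proposition}\label{P:small}
Let $\varphi$ be as in Proposition \ref{P:unit}, let $\eta$ be small enough, and let $T\le\eta^{-K}$. Suppose that $u$ is a smooth solution with $\|u_{\le N}(0)\|^2\le\frac14\eta_NN$ for all dyadic $N\ge1$. Then \eqref{E:boot} holds. Moreover, with $\varphi_N=\varphi(\cdot/N)$, we have for $N\geq1$ and $0\le t\le T$
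\begin{gather}
|\la\varphi_Nu(t),u(t)\ra-\la\varphi_Nu(0),u(0)\ra|\lesssim N\eta_N^{2-2\kappa},\label{E:phiN}\\
\|u_{[N,2N)}\|_{L_x^\infty L^2_{[0,T]}}^2\lesssim N^{-1}\eta_N^{1-\kappa}.\label{E:smoothN}
\end{gather}
\end{proposition}

\begin{proof}
Suppose first that \eqref{E:boot} holds on $[0,T]$. The rescaled solution $N^{-1}u(N^{-3}t,N^{-1}x)$ satisfies \eqref{E:boot} with $\eta_N$ in place of $\eta$. It does so on an interval of length $N^3T\le\eta_N^{-K}$, since $K\delta>3$. The class $\cW$ is invariant under dilations, so the statement $(P_{N'})$ for the rescaled solution is the statement $(P_{NN'})$ for $u$.

An $N$-admissible form contains at least one factor $u$ with $y\ge N/2$. Since $u$ is smooth, $(P_N)$ holds for all sufficiently large $N$, with $e_N=C(u)N^{-10}$. By Proposition \ref{P:unit} and downward induction, it holds for every $N\ge1$. The same proposition then gives \eqref{E:phiN}, \eqref{E:smoothN}, and
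\[
\|u_{\le N}(t)\|^2\le\|u_{\le2N}(0)\|^2+CN\eta_N^{2-2\kappa}\le\tfrac34\eta_NN .
\]
This improves \eqref{E:boot}. The quantity $\sup_N(\eta_NN)^{-1}\|u_{\le N}(t)\|^2$ is continuous in $t$, because $\eta_NN\ge\eta$. A continuity argument now removes the initial assumption.
\end{proof}

Theorem \ref{T:freeze} follows at once. Take $\delta=1$, choose $\kappa$ small, increase $K$, and use \eqref{E:phiN} with $N=1$ and with $4\eta$ in place of $\eta$. If $\eta$ is not small, the conclusion follows from conservation of mass.

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\delta=\min\{1,1+2s\}$, take $K$ large, and choose $\kappa$ so that $2\kappa<1-2s$. Choose $\varphi$ with $1_{[1,2]}\le\varphi\le1_{[1/2,4]}$. Put $R=\|u_0\|_{H^s}$, and fix $T>0$.

For $\lambda\ge1$, the solution $\lambda^{-1}u(\lambda^{-3}t,\lambda^{-1}x)$ satisfies the hypothesis on the data in Proposition \ref{P:small} with
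\[
\eta=CR^2\lambda^{-\delta}.
\]
We need $\eta$ to be small and $\lambda^3T\le\eta^{-K}$. Both conditions hold if
\[
\lambda=C'(1+R)^{\frac{2K}{\delta K-3}}(1+T)^{\frac1{\delta K-3}}
\]
with $C'$ large. Scaling back, we obtain for $0\le t\le T$ and dyadic $N\geq1$
\[
\|u_{\le\lambda}(t)\|^2\le\eta\lambda,\qquad\|u_{[\lambda N,2\lambda N)}(t)\|^2\le\|u_{[\lambda N/2,4\lambda N]}(0)\|^2+C\lambda N\eta_N^{2-2\kappa}.
\]
The series $\sum_NN^{1+2s-\delta(2-2\kappa)}$ converges. Therefore
\[
\|u(t)\|_{H^s}^2\lesssim\max\{1,\lambda^{2s}\}\,\eta\lambda+R^2+\lambda^{1+2s}\eta^{2-2\kappa}\lesssim\lambda^{2|s|}R^2 .
\]
For $K$ large enough, this gives \eqref{E:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:weak}]
Approximate $u_0$ in $H^s$ by smooth data, and let $u^{(n)}$ be the corresponding solutions. If $s\ge\frac14$, the local theory of \cite{KPV1} gives continuous dependence and an existence time that depends only on the $H^s$ norm. So \eqref{E:main} passes to the limit, and the solution is global.

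Let $s<\frac14$, fix $T$, and take $\lambda$ and $\eta$ as in the previous proof, independently of $n$. By \eqref{E:boot} and Bernstein's inequality, $|u^{(n)}_{[\lambda N,2\lambda N)}|\lesssim\lambda N\eta_N^{1/2}$. Combining this with \eqref{E:smoothN} gives
\[
\|u^{(n)}_{[\lambda N,2\lambda N)}\|_{L_x^\infty L^3_{[0,T]}}^3\lesssim\eta_N^{\frac32-\kappa}.
\]
Thus the high frequency parts of $u^{(n)}$ are small in $L^3_{loc}$, uniformly in $n$. For each fixed $N$, the low frequency parts $u^{(n)}_{\le N}$ are uniformly bounded. It follows that the functions $\nabla V(u^{(n)})$ are uniformly integrable on compact sets. By the equation, $\la u^{(n)}(t),\phi\ra$ is then equicontinuous in $t$ for each test function $\phi$.

Along a subsequence, $u^{(n)}(t)$ therefore converges weakly in $H^s$, uniformly for $t\in[0,T]$. The limit $u$ is weakly continuous, has initial value $u_0$, and satisfies \eqref{E:main}. For each $N$, the functions $u^{(n)}_{\le N}$ converge pointwise and boundedly to $u_{\le N}$. Hence $u^{(n)}\to u$ in $L^3_{loc}$, and $u$ solves \eqref{E:sys} in the sense of distributions. Negative times are treated in the same way, and a diagonal argument in $T$ completes the proof.
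\end{proof}

\end{document}
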